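\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pf}{Pf}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Marginal irrelevance of random boundary fields for the critical planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the critical Ising model on a square of $\Z^2$ with a symmetric random magnetic field on the boundary. This disorder is marginal, and Cardy predicted in 1991 that it is marginally irrelevant. We prove the prediction for fields of fixed strength with $|\tanh h|\le 1/2$: the law of the spins in the bulk is asymptotically that of the free boundary condition. We also show that the squared effective field at scale $N$ is $O(1/\log N)$, which is the predicted order. As an application, independent $\pm$ boundary conditions have the same limiting spin correlations as free boundary conditions.
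\end{abstract}

\maketitle

\section{Introduction}

The effect of weak quenched disorder on a critical point is usually discussed through the criterion of Harris \cite{Har}, which Diehl and N\"usser \cite{DN} adapted to disorder on a surface. For the planar Ising model with a random field along its boundary the criterion gives no answer, because the boundary spin and one-dimensional white noise both have scaling dimension $1/2$. In 1991 Cardy \cite{Car} analysed this case with replicas and the renormalization group. He predicted that a weak random boundary field is \emph{marginally irrelevant}. Its effective variance at scale $N$ should decay like $1/\log N$, leaving the critical behavior of the free boundary up to logarithmic corrections. Simulations support this \cite{PBTI}. To our knowledge there has been no proof for any fixed positive strength of the field.

Rigorous work on marginal disorder has mostly concerned directed models, where the disorder turns out to be relevant. Marginal relevance for pinning models was proved in \cite{GLT} and made sharp in \cite{BL}. Following \cite{AKQ}, scaling limits with a disorder strength that tends to zero were obtained from chaos expansions in \cite{CSZ}, and in \cite{BS} for the Ising model in a bulk random field.

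Our question is motivated by the work of Wu \cite{Wu} on half-space directed polymers. It shows that a random environment on the wall can be replaced by its mean in the scaling limit. The proof compares the model with an explicit half-space kernel, controls the boundary noise by a second moment in which a logarithmic sum over scales appears, and treats the remaining environment as a perturbation of that kernel. The logarithm is an obstacle there, and the variance of the noise is taken polynomially small in order to beat it.

We ask the same question for the Ising model, but the noise keeps a fixed strength and a logarithmic sum over scales works in our favor. The \textbf{main Theorem~\ref{main}} states that the random boundary field can be replaced by its mean, which is zero, without changing the law of the bulk spins in the limit. Theorem~\ref{rate} bounds the effective field by the order that Cardy predicted.

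The result covers independent $\pm$ boundary conditions. At low temperature these were studied by van Enter, Neto\v{c}n\'y and Schaap \cite{ENS}, who showed that the boundary selects the plus or the minus phase, depending on the volume. At the critical point we find that it selects nothing; see Section~\ref{application}.

Several ideas are borrowed. Playing a deterministic bound against the fluctuations of the disorder goes back to Aizenman and Wehr \cite{AW}. The linear system of Section~\ref{estimates} is a lattice version of the auxiliary boundary fermion of \cite{CZ}, and the quadratic identity behind our estimates is modelled on Smirnov's primitive of the squared fermionic observable \cite{Smi}. Boundary correlations of the pure model were computed by McCoy and Wu \cite{MW}.

\subsection*{Outline}
Section~\ref{definitions} defines the model and states the results, and Section~\ref{heuristics} explains the proof. Section~\ref{tools} collects the tools that we quote. The deterministic estimates are stated in Section~\ref{estimates} and proved in the appendix. The two theorems are proved in Section~\ref{proofs}, and Section~\ref{application} treats random boundary conditions.

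\section{Definitions of the model and main results}\label{definitions}

\subsection{Ising model with a random boundary field}
Throughout, $\beta=\frac12\log(1+\sqrt2)$ is the critical inverse temperature and
\[
\tau:=\tanh\beta=e^{-2\beta}=\sqrt2-1 .
\]
Let $Q_N=\{1,\dots,N\}^2$, and let $\partial Q_N$ be the set of sites having a coordinate equal to $1$ or $N$. For $h\in\mathbb R^{\partial Q_N}$ define a probability measure on $\{\pm1\}^{Q_N}$ by
\[
\mu_N^h(\sigma)\propto\exp\Big(\beta\sum_{\{i,j\}:\,i\sim j}\sigma_i\sigma_j+\sum_{i\in\partial Q_N}h_i\sigma_i\Big).
\]
Thus $\mu_N^0$ is the measure with free boundary condition. Thermal averages are written $\la\cdot\ra$, while $\Pro$ and $\E$ refer to the disorder.

\begin{defn}
A random field $h$ is \emph{admissible} if its law is unchanged when the sign of any one coordinate is reversed, and $|\tanh h_i|\le1/2$ at every site other than the corners of $Q_N$.
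\end{defn}

Given the magnitudes $|h_i|$, the signs of an admissible field are independent and uniform. The magnitudes may be deterministic or dependent.

\subsection{Main results}
Let $Q_{N,\epsilon}=\{i\in Q_N:\dist(i,\partial Q_N)\ge\epsilon N\}$ and
\[
D_{N,\epsilon}(h):=\max_{\omega\in\{\pm1\}^{Q_{N,\epsilon}}}\left|\log\frac{\mu_N^h(\sigma=\omega\text{ on }Q_{N,\epsilon})}{\mu_N^0(\sigma=\omega\text{ on }Q_{N,\epsilon})}\right| .
\]

\begin{thm}\label{main}
Fix $\epsilon\in(0,1/2)$. For any sequence of admissible fields $h^{(N)}$ on $\partial Q_N$, we have $D_{N,\epsilon}(h^{(N)})\to0$ in probability as $N\to\infty$.
\end{thm}

For the quantitative result we use the half-plane $\Z\times\mathbb N$, defined as the limit of the strips $\Z\times\{1,\dots,d\}$ with free boundary. We write $\sigma_x$ for the spin at the boundary site $(x,1)$.

\begin{thm}\label{rate}
There is a universal constant $C$ with the following property. Let $N\ge 3$ and let $h$ be an admissible field on the boundary sites $1,\dots,N$ of the half-plane. Then for every boundary site $y\in[2N,3N]$,
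\[
\E\big[\la\sigma_y\ra_h^2\big]\le\frac{C}{N\log N}.
\]
\end{thm}

\begin{rk}
Linear response in $h$ gives the order $1/N$, so the factor $1/\log N$ measures the decay of the effective variance. We do not prove a matching lower bound. The restriction $|\tanh h_i|\le1/2$ enters through the inequality $(2+\sqrt2)/4<1$, and we do not expect it to be necessary.
\end{rk}

\section{Heuristics and ideas of proof}\label{heuristics}

Put $t_x=\tanh h_x$. Boundary correlations decay like $1/|x-y|$, so the magnetization $m(t)=\la\sigma_y\ra_h$ of Theorem~\ref{rate} is proportional to $\sum_{x\le N}t_x/(y-x)$ at first order. Hence $\sqrt N\,m$ is of order one at first order, for every $N$. This is marginality. The higher terms of the expansion carry powers of $\log N$ and cannot be summed one by one at fixed disorder.

We use only the orthogonality of the chaos expansion, and estimate none of its coefficients. Let $t^s$ be the field with its signs reversed to the right of $s$. Since $m$ is odd, each term of its expansion involves an odd number of sites. Any tiling of the boundary by intervals therefore has a tile whose reversal changes the sign of that term. Each length $\ell$ then contributes $\E[m^2]/\ell$ to the left side of
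\[
\E\sum_{p\ne s}\frac{|m(t^s)-m(t^p)|^2}{(s-p)^2}\ \gtrsim\ \log N\cdot\E[m^2].
\]
In other words, $s\mapsto m(t^s)$ is at least as rough as a Brownian path, which misses $H^{1/2}$ by a logarithm.

On the other hand, planarity and criticality bound a weighted version of the same double sum by $C/N$, for \emph{every} field $t$. The weights are ratios of partition functions, and they only help after averaging over the signs. The two bounds give $\E[m^2]\le C/(N\log N)$.

To reach the bulk we must also control observables that are even in $t$. The identity that gives the deterministic bound also bounds the even responses of the boundary by the odd ones. A determinant formula then decouples the boundary from an arbitrary configuration on a distant row.

\section{Pfaffians and mixing}\label{tools}

The first tool is the Pfaffian formula of Groeneveld, Boel and Kasteleyn \cite{GBK}. The determinant follows from it by summation over principal minors; see \cite{Ste}.

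\begin{lem}\label{pfaffian}
Consider a zero-field Ising model on a finite planar graph, and vertices $x_1,\dots,x_n$ in cyclic order on the outer face. Let $J(i,j)=\sgn(j-i)$ and $\Gamma(i,j)=J(i,j)\la\sigma_{x_i}\sigma_{x_j}\ra$. Then $\la\prod_{i\in S}\sigma_{x_i}\ra=\Pf\Gamma_S$ when $|S|$ is even. Consequently, with $T=\operatorname{diag}(t_i)$,
\[
\Big\la\prod_i(1+t_i\sigma_{x_i})\Big\ra^2=\det(I-JT\Gamma T).
\]
\end{lem}

The second tool is the inequality of Ding, Song and Sun \cite{DSS}.

\begin{lem}\label{dss}
Consider a ferromagnetic Ising model on a finite graph, a vertex $o$ and a set $B\not\ni o$. For every external field, $\la\sigma_o\mid\sigma_B\equiv+\ra-\la\sigma_o\mid\sigma_B\equiv-\ra$ is at most its value in zero field.
\end{lem}

It yields a mixing estimate that is uniform in the field. For disjoint sets $A,B$ in a finite subgraph of $\Z^2$, let $\phi_{A,B}$ be the critical FK-Ising measure with $A\cup B$ wired, and put
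\[
\Delta(A,B):=-4\log\phi_{A,B}(\text{no open path joins $A$ to $B$}).
\]

\begin{lem}\label{mixing}
In any external field, for any positive function $W$ of $\sigma_A$ and any $\omega,\omega'$,
\[
\big|\log\la W\mid\sigma_B=\omega\ra-\log\la W\mid\sigma_B=\omega'\ra\big|\le\Delta(A,B).
\]
\end{lem}

\begin{proof}
Let $\Psi(\xi,\omega)$ be the logarithm of the probability that $\sigma_A=\xi$ and $\sigma_B=\omega$. Put
\[
K(\xi,\omega)=\Psi(\xi,\omega)-\Psi(\xi,-)-\Psi(-,\omega)+\Psi(-,-).
\]
By the FKG lattice condition $K$ increases in each argument, so $0\le K\le K(+,+)$. The conditional laws of $\sigma_A$ given $\omega$ and $\omega'$ thus have a ratio between $e^{-2K(+,+)}$ and $e^{2K(+,+)}$.

Now contract $A$ to a vertex $o$. The field at $o$ does not affect $K(+,+)$, and we can choose it so that the difference in Lemma~\ref{dss} equals $2\tanh(K(+,+)/4)$. In zero field this formula holds by symmetry. So $K(+,+)$ is at most its zero-field value, which is $\Delta(A,B)/2$ by the Edwards--Sokal coupling.
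\end{proof}

By \cite{DHN}, the probability that an open path crosses a rectangle of given aspect ratio stays away from $0$ and $1$, uniformly in the size and in the boundary condition. Combining rectangles with the FKG inequality gives the following standard consequences.
\begin{itemize}
\item[(M1)] In $Q_N$, let $A$ be the boundary sites within distance $\delta N$ of a corner and $B=Q_{N,\epsilon}$, with $\delta\le\epsilon/10$. Then $\Delta(A,B)\le C(\delta/\epsilon)^c$ for large $N$.
\item[(M2)] In a rectangle of height $d$, let $B$ be the two end columns and let $A$ be at distance at least $kd$ from $B$, with $k\ge1$. Then $\Delta(A,B)\le Ce^{-ck}$.
\item[(M3)] In a rectangle of height $d\ge\theta N/2$ and any width, let $A$ be $N$ consecutive sites of the top row and $B$ the bottom row. Then $\Delta(A,B)\le C(\theta)$.
\end{itemize}

\section{Estimates on the boundary kernel}\label{estimates}

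Everything in this section is deterministic. The proofs are in the appendix.

Let $\Lambda=\{1,\dots,N\}$, $\Z^*=\Z+\frac12$ and $\Lambda^*=\{\frac12,\dots,N+\frac12\}$. In the strip $\Z\times\{1,\dots,d\}$ with free boundary and zero field, write $x$ for the site $(x,1)$ and $x'$ for $(N+1-x,d)$. The sites $1,\dots,N,1',\dots,N'$ are then in cyclic order. Set
\[
G_d(x,y)=\sgn(y-x)\la\sigma_x\sigma_y\ra,\qquad H_d(x,y)=\la\sigma_x\sigma_{y'}\ra,
\]
\[
Z_d(t,t')=\Big\la\prod_{x\in\Lambda}(1+t_x\sigma_x)(1+t'_x\sigma_{x'})\Big\ra ,\qquad \rho=\frac{1+\sqrt2}{\pi},\qquad\kappa=2+\sqrt2 .
\]

\begin{lem}\label{kernel}
As $d\to\infty$, $G_d$ converges entrywise to an antisymmetric kernel $G$ satisfying
\begin{equation}\label{commutator}
(y-x)G(x,y)=\rho-L(x,y).
\end{equation}
Here $L$ is real and symmetric, $\|L\|_{\ell^2\to\ell^2}\le\kappa/2$ and $|L(x,y)|\le C/(1+|x-y|)$. Moreover, $G_d-G$ and $H_d$ extend to entire functions of $(x,y)$ that are bounded by $C/d$ when $|\operatorname{Im}x|,|\operatorname{Im}y|\le d/8$.
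\end{lem}

From now on $t\in[-\frac12,\frac12]^\Lambda$, $T=\operatorname{diag}(t_x)$, and $J,G$ are restricted to $\Lambda$. The limit $Z(t):=\lim_dZ_d(t,0)$ is at least $2^{-N}$, and $Z(t)^2=\det(I-JTGT)$. Hence for $c\in\C$ and a \emph{source} $\varphi\in\C^\Lambda$ the system
\begin{equation}\label{system}
b=c\one+JT\psi,\qquad\psi=\varphi+GTb
\end{equation}
has a unique solution. Put $f=Tb$ and $a_s=c+\sum_y\sgn(y-s)t_y\psi_y$ for $s\in\Z^*$. The function $a$ is constant on each side of $\Lambda$, and \eqref{system} is equivalent to
\begin{equation}\label{local}
a_{x-1/2}-a_{x+1/2}=2t_x\psi_x,\qquad f_x=t_x\,\frac{a_{x-1/2}+a_{x+1/2}}2,\qquad\psi=\varphi+Gf,
\end{equation}
together with $c=(a_{-\infty}+a_{+\infty})/2$. We refer to $a$ as the solution, and define
\[
\|a\|^2=\sum_{s\in\Lambda^*}|a_s|^2,\qquad\chi_z(x)=\frac1{x-z},\qquad F^a(z)=\sum_{x\in\Lambda}\chi_z(x)f_x .
\]

Two solutions will be used. Let $v$ be the one with $(c,\varphi)=(1,0)$; it is real. For $w\notin[0,N+1]$, let $u=u^w$ be the one with $(c,\varphi)=(0,\chi_w)$. Define
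\[
m_w=F^v(w),\qquad S(w,z)=F^{u^w}(z),\qquad Y_{p,s}=|v_pu_s-u_pv_s| .
\]
These are functions of $t$. For $p\in\Z^*$ let $t^p_x=\sgn(p-x)\,t_x$.

\begin{lem}\label{flips}
\begin{itemize}
\item[(i)] We have $v_{\pm\infty}=1$ and $S(w,z)=-S(z,w)$. A solution with $c=0$ and source $\varphi$ has $a_{-\infty}=-a_{+\infty}=\sum_x\varphi_xf^v_x$. In particular $u_{\mp\infty}=\pm m_w$.
\item[(ii)] For $p\in\Z^*$ we have $v_p(t)\,v_p(t^p)=1$ and $u_p(t)/v_p(t)=-m_w(t^p)$. In particular $m_w(-t)=-m_w(t)$.
\item[(iii)] For $p,s\in\Z^*$ we have $Y_{p,s}(t^p)\,Y_{p,s}(t^s)=|m_w(t^s)-m_w(t^p)|^2$.
\end{itemize}
\end{lem}

For $\eta\in(0,1)$ let $\mathcal W_\eta=\{w\in\C:\eta N\le\dist(w,[0,N+1])\le2N\}$, and put
\[
R_w=\big(\|u^w\|^2+N|m_w|^2\big)^{1/2},\qquad\mathcal E_w=\sum_{p\in\Lambda^*}\ \sum_{s\in\Z^*\setminus\{p\}}\frac{Y_{p,s}^2}{(s-p)^2}.
\]

\begin{lem}\label{apriori}
There is $C=C(\eta)$ such that for all $t\in[-\frac12,\frac12]^\Lambda$ and $w,z\in\mathcal W_\eta$,
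\[
\|v\|^2\le CN,\qquad R_w\le C,\qquad N|S(w,z)|\le CR_w,\qquad\mathcal E_w\le C/N .
\]
\end{lem}

\section{Proof of the main theorems}\label{proofs}

In the next two propositions $t=\tanh h$, where $h$ is an admissible field on $\Lambda$. So $t^p$ has the law of $t$ for each $p$.

\begin{prop}\label{small}
For $w\in\mathcal W_\eta$ and $N\ge3$, with $C=C(\eta)$,
\[
\E|m_w|^2\le\frac C{N\log N},\qquad\E R_w^2\le\frac C{\log\log N}.
\]
\end{prop}

\begin{proof}
Write $m=m_w$. Lemma~\ref{flips}(iii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{weights}
\E|m(t^s)-m(t^p)|^2\le\E Y_{p,s}^2 .
\end{equation}
Write $t_x=|t_x|\varepsilon_x$ with independent uniform signs. Given the magnitudes, expand
\[
m=\sum_{A\subset\Lambda}\widehat m(A)\prod_{x\in A}\varepsilon_x .
\]
Only sets of odd size occur, because $m$ is odd. By orthogonality, for $p<s$,
\[
\E|m(t^s)-m(t^p)|^2=4\,\E\sum_A|\widehat m(A)|^2\,\one\{|A\cap(p,s)|\text{ is odd}\}.
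\]
Fix $\ell\in\{1,\dots,N\}$. The intervals $(p,p+\ell)$ with $p\in\Z^*$ form $\ell$ tilings of $\Z$. If $|A|$ is odd, each tiling has a tile containing an odd number of points of $A$. That tile has an endpoint in $\Lambda^*$, so it appears in $\mathcal E_w$. By \eqref{weights} and Lemma~\ref{apriori},
\[
\frac CN\ge\E\,\mathcal E_w\ge4\,\E|m|^2\sum_{\ell=1}^N\frac{\ell}{\ell^2}.
\]
This proves the first bound.

For the second we may assume that $N$ is large. Let $\lambda=(\log N)^{-1/4}$ and $q_s=u_s/v_s=-m(t^s)$. For $s\in\Lambda^*$, divide $|q_s|\le|q_s-q_p|+|q_p|$ by $p-s$ and sum over $\lambda N\le p-s\le N$. These $p$ lie in $P=\{\frac12,\dots,2N+\frac12\}$. Since $|v_s||q_s-q_p|=Y_{s,p}/|v_p|$, we obtain
\[
\tfrac12\log(1/\lambda)\,|u_s|\le\Big(\sum_{p\ne s}\frac{Y_{s,p}^2}{(p-s)^2}\Big)^{1/2}\Big(\sum_{p\in P}v_p^{-2}\Big)^{1/2}+\frac{|v_s|}{\lambda N}\sum_{p\in P}|q_p| .
\]
Take the $\ell^2$ norm over $s\in\Lambda^*$ and then the expectation. By Lemma~\ref{flips}(ii) we have $\E v_p^{-2}=\E v_p^2$ and $\E|q_p|=\E|m|$. Lemma~\ref{apriori} and the first bound give
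\[
\log(1/\lambda)\,\E\|u\|\le C+C\lambda^{-1}(\log N)^{-1/2}\le C .
\]
Hence $\E R_w\le C/\log\log N$, and we conclude with $R_w\le C$.
\end{proof}

The next proposition decouples the random field from an arbitrary field on the opposite side of a strip.

\begin{prop}\label{strip}
Fix $\theta\in(0,1)$ and let $d=\lfloor\theta N\rfloor$. As $N\to\infty$,
\[
\sup_{t'\in[-1/2,1/2]^\Lambda}\left|\frac{Z_d(t,t')}{Z(t)\,Z_d(0,t')}-1\right|\longrightarrow0\quad\text{in probability.}
\]
\end{prop}

\begin{proof}
Constants may depend on $\theta$. Let
\[
\mathbb J=\begin{pmatrix}J&\one\one^{\top}\\-\one\one^{\top}&J\end{pmatrix},\qquad
\mathbb G=\begin{pmatrix}G_d&H_d\\-H_d^{\top}&G_d\end{pmatrix},\qquad\mathbb T=\operatorname{diag}(t,t').
\]
By Lemma~\ref{pfaffian}, the map $\mathbf A:(b,\psi)\mapsto(b-\mathbb{J}\mathbb{T}\psi,\ \psi-\mathbb{G}\mathbb{T}b)$ has determinant $Z_d(t,t')^2$. Let $\mathbf A_0$ be the same map with $J\oplus J$ and $G\oplus G$ in place of $\mathbb J$ and $\mathbb G$. Its determinant is $Z(t)^2Z(t')^2$, and inverting it means solving \eqref{system} for $t$ and for $t'$.

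Let $\mathcal C=\{z:\dist(z,[0,N+1])=d/8\}$. This contour has length at most $CN$, and it lies in $\mathcal W_{\theta/16}$ for large $N$. By Lemma~\ref{kernel} and Cauchy's formula, each block $E$ of $\mathbb G-G\oplus G$ satisfies
\begin{equation}\label{cauchy}
E(x,y)=\frac1{(2\pi i)^2}\oint_{\mathcal C}\oint_{\mathcal C}E(w,z)\chi_w(x)\chi_z(y)\,dw\,dz,\qquad|E(w,z)|\le\frac CN .
\end{equation}
Let $\mathcal H=\C\oplus L^2(\mathcal C,|dz|/N)$. Define $\mathbf I:\mathcal H\to\C^\Lambda\times\C^\Lambda$ and $\mathbf O_t:\C^\Lambda\times\C^\Lambda\to\mathcal H$ by
\[
\mathbf I(c,g)=\Big(c\one,\ N^{-1/2}\!\int_{\mathcal C}g(w)\chi_w\,|dw|\Big),\qquad
\mathbf O_t(b,\psi)=\Big(\sum_xt_x\psi_x,\ z\mapsto\sqrt N\sum_x\chi_z(x)t_xb_x\Big).
\]
Then \eqref{cauchy} gives $\mathbf A_0-\mathbf A=(\mathbf I\oplus\mathbf I)\,\mathbf K\,(\mathbf O_t\oplus\mathbf O_{t'})$, where $\mathbf K$ does not depend on $t,t'$. On the two scalar components $\mathbf K$ is $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, and on the $L^2$ components it has a bounded kernel. So its Hilbert--Schmidt norm satisfies $\|\mathbf K\|_2\le C$. By cyclicity of the determinant,
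\begin{equation}\label{fredholm}
\Big(\frac{Z_d(t,t')}{Z(t)Z(t')}\Big)^2=\det\big(I-\mathbf K(\mathbf S_t\oplus\mathbf S_{t'})\big).
\end{equation}
Here $\mathbf S_t$ applies $\mathbf I$, solves \eqref{system}, and applies $\mathbf O_t$. By Lemma~\ref{flips}(i),
\[
\mathbf S_t(c,g)=\Big(\int_{\mathcal C}\sqrt N\,m_w\,g(w)\frac{|dw|}N,\ \ z\mapsto c\sqrt N\,m_z+\int_{\mathcal C}NS(w,z)\,g(w)\frac{|dw|}N\Big).
\]
Lemma~\ref{apriori} gives $\|\mathbf S_t\|_2^2\le C\int_{\mathcal C}R_w^2\,|dw|/N\le C$, and likewise $\|\mathbf S_{t'}\|_2\le C$. Proposition~\ref{small} gives $\E\|\mathbf S_t\|_2^2\to0$.

For trace class operators, $|\det(I+A)-\det(I+B)|\le\|A-B\|_1e^{1+\|A\|_1+\|B\|_1}$; see \cite{Sim}. Since $\mathbf S_0=0$ and $Z(0)=1$, \eqref{fredholm} yields
\[
\left|\Big(\frac{Z_d(t,t')}{Z(t)Z(t')}\Big)^2-\Big(\frac{Z_d(0,t')}{Z(t')}\Big)^2\right|\le C\|\mathbf S_t\|_2 .
\]

It remains to bound $Z_d(0,t')/Z(t')$ from below. For every $d'\ge d$, the number $Z_{d'}(0,t')$ is an average of the conditional expectation of $\prod_x(1+t'_x\sigma_{x'})$ given the row at distance $d-1$ from the top. By Lemma~\ref{mixing} and (M3), applied in wide rectangles, this conditional expectation varies by at most a factor $C$. Letting $d'\to\infty$ gives $Z_d(0,t')/Z(t')\ge1/C$. The supremum in the statement is therefore at most $C\|\mathbf S_t\|_2$.
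\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\delta\le\epsilon/10$ and $\theta\le\delta/4$, and let $d=\lfloor\theta N\rfloor$ and $B=Q_{N,\epsilon}$. We switch off the field in five stages. Switching it off on a set $A$ divides the law of $\sigma_B$ by $\la W\mid\sigma_B\ra/\la W\ra$. Here $W=\prod_{i\in A}(1+\sigma_i\tanh h_i)$, and the averages are taken without the field on $A$. So at each stage it suffices to bound the oscillation of $\log\la W\mid\sigma_B\ra$.

\emph{Step 1: the corners.} Let $A$ be the boundary sites within distance $\delta N$ of a corner. By Lemma~\ref{mixing} and (M1), the oscillation is at most $C(\delta/\epsilon)^c$.

\emph{Step 2: one side.} Let $A$ be what remains of the bottom side. Let $t=\tanh h$ on $A$, extended by zero to $\Lambda$. Consider the rectangle
\[
\mathcal R=I'\times\{1,\dots,d\},\qquad I'=\Z\cap[\delta N/2,\,N-\delta N/2].
\]
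It is disjoint from $B$, and no field acts in it once the field on $A$ is off. Hence $\la W\mid\sigma_B\ra$ is an average of $\Phi(\zeta):=\la W\mid\sigma=\zeta\text{ outside }\mathcal R\ra$. This function depends only on the row above $\mathcal R$ and the two columns next to it.

The row above acts as a field $\pm\beta$ on the top row of $\mathcal R$. Let $t'\in\{0,\pm\tau\}^\Lambda$ be the hyperbolic tangent of this field, extended by zero, and note that $\tau<1/2$. By Lemma~\ref{mixing} and (M2), changing the two columns changes $\log\Phi$ by at most $Ce^{-c\delta/\theta}$. By the Markov property in the strip, $Z_d(t,t')/Z_d(0,t')$ is an average of $\Phi$ over the two columns. The oscillation of $\log\Phi$ is therefore at most
\[
Ce^{-c\delta/\theta}+2\sup_{t'}\left|\log\frac{Z_d(t,t')}{Z(t)Z_d(0,t')}\right| .
\]
The last term tends to zero in probability by Proposition~\ref{strip}.

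\emph{Step 3: conclusion.} The bound in Step 2 does not depend on the field on the other sides, so it applies to the four sides in turn. Thus $D_{N,\epsilon}$ is at most $C(\delta/\epsilon)^c+Ce^{-c\delta/\theta}$ plus a term that tends to zero in probability. Let $N\to\infty$, then $\theta\to0$, and finally $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rate}]
Add $y$ to $\Lambda$ with a parameter $t_y$, so that $\la\sigma_y\ra_h=\partial_{t_y}\log Z$ at $t_y=0$. The determinant of the system \eqref{system} is $Z^2$, and Jacobi's formula gives
\[
2\la\sigma_y\ra_h=-\psi^{(1)}_y-b^{(2)}_y .
\]
The first solution has right side $\one_\Lambda$ in the equation for $b$, so $\psi^{(1)}_y=\sum_xG(y,x)f^v_x$. The second has $c=0$ and source $G(\cdot,y)$, so $b^{(2)}_y=-\sum_xG(x,y)f_x^v$ by Lemma~\ref{flips}(i). Hence $\la\sigma_y\ra_h=\sum_xG(x,y)f^v_x$.

By \eqref{commutator}, $G(x,y)=-\rho\chi_y(x)+O(N^{-2})$ on $\Lambda$. Also $\sum_x|f_x^v|\le\sqrt N\|v\|\le CN$. Therefore $\la\sigma_y\ra_h=-\rho\,m_y+O(1/N)$. Since $y\in\mathcal W_{1/2}$, Proposition~\ref{small} finishes the proof.
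\end{proof}

\section{Application to random boundary conditions}\label{application}

Let $\xi$ be a configuration of independent uniform signs outside $Q_N$, and let $\la\cdot\ra^\xi_N$ be the critical Ising measure on $Q_N$ with boundary condition $\xi$. This is $\mu_N^h$ with $h_i=\beta\sum_{j\notin Q_N,\,j\sim i}\xi_j$. Away from the corners $|\tanh h_i|=\sqrt2-1<1/2$, so the field is admissible.

By Theorem~\ref{main}, every event in $Q_{N,\epsilon}$ has asymptotically the same probability under $\xi$ as under the free boundary condition. Renormalized spin correlations agree as well.

\begin{cor}
Let $z_1,\dots,z_k$ be distinct points of $(0,1)^2$, and let $O_N=\prod_j\sigma_{\lfloor Nz_j\rfloor}$. Then
\[
N^{k/8}\big(\la O_N\ra_N^\xi-\la O_N\ra_N^{\mathrm{free}}\big)\longrightarrow0\quad\text{in probability.}
\]
The same holds for any sequence of admissible fields. In particular, the magnetization is $o(N^{-1/8})$ in probability.
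\end{cor}

\begin{proof}
Choose $\epsilon$ so that all $z_j$ lie in $(\epsilon,1-\epsilon)^2$, and let $B=Q_{N,\epsilon}$. By the Markov property, the density $r$ of the two laws on $B$ depends only on $\sigma_{\partial B}$. So the difference of the two expectations equals $\big\la(r-1)\la O_N\mid\sigma_{\partial B}\ra\big\ra_N^{\mathrm{free}}$. By Ginibre's inequality \cite{Gin}, $|\la O_N\mid\sigma_{\partial B}\ra|\le\la O_N\mid\sigma_{\partial B}\equiv+\ra$. The latter is at most $CN^{-k/8}$, because $N^{k/8}$ times it converges \cite{CHI1}. Finally $\max|r-1|\to0$ in probability by Theorem~\ref{main}.
\end{proof}

The renormalized free correlations have conformally covariant limits \cite{CHI2}. The correlations with random boundary conditions thus converge in probability to the same limits.

\appendix
\section{Proofs for Section~\ref{estimates}}

\begin{proof}[Proof of Lemma~\ref{kernel}]
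We build the strip by elementary moves, as in \cite{GP}, and follow the linear relation $\psi=\Gamma f$, with $\Gamma$ as in Lemma~\ref{pfaffian}.

Attaching a pendant edge at $x$, whose tip becomes the boundary vertex, multiplies row and column $x$ of $\Gamma$ by $\tau$. It sends $(f_x,\psi_x)$ to $(f_x/\tau,\tau\psi_x)$.

Next add an edge between consecutive boundary vertices $x$ and $y=x+1$. Put $g=\Gamma(x,y)$. By the Pfaffian formula, for $i,j\notin\{x,y\}$ the new entries are
\begin{gather*}
\widetilde\Gamma(i,j)=\Gamma(i,j)+\tau\,\frac{\Gamma(i,y)\Gamma(j,x)-\Gamma(i,x)\Gamma(j,y)}{1+\tau g},\qquad\widetilde\Gamma(x,y)=\frac{g+\tau}{1+\tau g},\\
\widetilde\Gamma(i,x)=\frac{\Gamma(i,x)+\tau\Gamma(i,y)}{1+\tau g},\qquad\widetilde\Gamma(i,y)=\frac{\Gamma(i,y)+\tau\Gamma(i,x)}{1+\tau g}.
\end{gather*}
Substitution shows that the new relation is the image of the old one under the following map. It multiplies $(f_x-\psi_x)\pm(f_y+\psi_y)$ by $\tau^{\pm1}$, and it fixes $f_x+\psi_x$, $f_y-\psi_y$ and all other coordinates.

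On $f_x=\hat fe^{ikx}$ and $\psi_x=i\hat\psi e^{ikx}$, a full row of pendant edges and a full row of horizontal edges act on $(\hat f,\hat\psi)$ by
\[
\mathsf P=\begin{pmatrix}1/\tau&0\\0&\tau\end{pmatrix}\qquad\text{and}\qquad
\mathsf B=\begin{pmatrix}\sqrt2-\cos k&\sin k\\\sin k&\sqrt2+\cos k\end{pmatrix}
\]
respectively.

Start from a row of isolated vertices, each counted both as a bottom and as a top vertex. This is the limit of vertical edges with infinite coupling. Take $f=\delta_0$ on the bottom and $f=0$ on the top, so that $\psi=0$ on the bottom and $\psi=-\delta_0$ on the top. Building $d$ rows downwards applies $\mathsf M=\mathsf B(\mathsf P\mathsf B)^{d-1}$ to the bottom data and leaves the top data unchanged. The data stay finitely supported, so the relation passes from wide rectangles to the strip, where correlations are summable. Taking Fourier transforms, we find
\[
G_d(x,y)=\frac1\pi\int_0^\pi\frac{\mathsf M_{21}}{\mathsf M_{11}}\sin\big(k(y-x)\big)\,dk,\qquad
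H_d(x,y)=\frac1\pi\int_0^\pi\frac{\cos\big(k(x+y-N-1)\big)}{\mathsf M_{11}}\,dk .
\]

Let $\mathsf s=\sin(k/2)$, $\mathsf r=\sqrt{1+\mathsf s^2}$ and $\sinh(\gamma/2)=\mathsf s$. The matrix $\mathsf{BP}$ has determinant $1$ and trace $4-2\cos k=2\cosh\gamma$. Since $\mathsf M=(\mathsf{BP})^d\mathsf P^{-1}$,
\[
\mathsf M_{11}=\tau\Big(\cosh d\gamma+\frac{\sqrt2\,\mathsf s}{\mathsf r}\sinh d\gamma\Big),\qquad\mathsf M_{21}=\frac{\cos(k/2)}{\mathsf r}\sinh d\gamma .
\]
Define
\[
\hat g(k)=\frac{\cos(k/2)}{\tau(\mathsf r+\sqrt2\,\mathsf s)},\qquad\text{so that}\qquad
0<-\hat g'(k)=\frac1{\sqrt2\,\tau\,\mathsf r(\mathsf r+\sqrt2\,\mathsf s)}\le\frac\kappa2 .
\]
On $[0,\pi]$ we have $\gamma\ge k/2$. Hence $|\mathsf M_{21}/\mathsf M_{11}-\hat g|$ and $1/\mathsf M_{11}$ are at most $Ce^{-dk/2}$. This gives the convergence to
\[
G(x,y)=\frac1\pi\int_0^\pi\hat g(k)\sin\big(k(y-x)\big)\,dk,
\]
as well as the claim about entire extensions.

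Since $\hat g(0)=\pi\rho$ and $\hat g(\pi)=0$, integration by parts gives \eqref{commutator}, where $L$ is the convolution operator with symbol $-\hat g'(|k|)$. The bound on the symbol gives the bound on the norm. A second integration by parts gives the decay of $L$.
\end{proof}

Both remaining proofs rest on one identity. Let $a,\tilde a$ be two solutions for the same $t$, with sources $\varphi,\tilde\varphi$. By \eqref{local},
\[
a_{x-1/2}\tilde a_{x-1/2}-a_{x+1/2}\tilde a_{x+1/2}=2(\psi_x\tilde f_x+\tilde\psi_xf_x).
\]
Since $G$ is antisymmetric, for any $\chi:\Lambda\to\C$ we get
\begin{multline}\label{master}
\sum_{x\in\Lambda}\chi(x)\big(a_{x-1/2}\tilde a_{x-1/2}-a_{x+1/2}\tilde a_{x+1/2}\big)\\
=2\sum_{x,y}\big(\chi(x)-\chi(y)\big)G(x,y)\tilde f_xf_y+2\sum_x\chi(x)(\varphi_x\tilde f_x+\tilde\varphi_xf_x).
\end{multline}

\begin{proof}[Proof of Lemma~\ref{flips}]
(i) Take $\chi=1$ in \eqref{master}. For $a=\tilde a=v$ it gives $v_{-\infty}^2=v_{+\infty}^2$, and the two values sum to $2$. If $a$ has $c=0$ and $\tilde a=v$, it gives $2a_{-\infty}=2\sum_x\varphi_xf^v_x$. For $a=u^w$ and $\tilde a=u^z$ it gives $S(w,z)+S(z,w)=0$.

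(ii) Let $v,\psi,f$ belong to $t$, and let $\tilde v,\tilde\psi,\tilde f$ be the same objects for $t^p$. By \eqref{local},
\[
\sgn(p-x)\big(v_{x-1/2}\tilde v_{x-1/2}-v_{x+1/2}\tilde v_{x+1/2}\big)=2(\psi_x\tilde f_x+\tilde\psi_xf_x).
\]
The right side sums to zero over $x$, and the left side sums to $2-2v_p\tilde v_p$. Hence $v_p(t)v_p(t^p)=1$, and in particular $v_p\ne0$.

Let $q_p=u_p/v_p$. Then $a^p:=u-q_pv$ is the unique solution of \eqref{local} that has source $\chi_w$ and vanishes at $p$. Changing its sign to the right of $p$, while keeping $\psi$ and $f$, gives a solution for $t^p$ with the same two properties. Thus
\begin{equation}\label{gauge}
a^p_s(t^p)=\sgn(p-s)\,a^p_s(t).
\end{equation}
At $s=-\infty$ and $s=+\infty$ this reads
\[
m_w(t^p)-q_p(t^p)=m_w(t)-q_p(t),\qquad-m_w(t^p)-q_p(t^p)=m_w(t)+q_p(t).
\]
Subtracting gives $m_w(t^p)=-q_p(t)$. The case $p=\frac12$ shows that $m_w$ is odd.

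(iii) Let $X=|q_s(t)-q_p(t)|=|m_w(t^s)-m_w(t^p)|$. We have $Y_{p,s}=|v_p||a^p_s|$ and $|a^p_s(t)|=|v_s(t)|X$. By (ii) and \eqref{gauge}, $Y_{p,s}(t^p)=X|v_s(t)|/|v_p(t)|$. By symmetry, $Y_{p,s}(t^s)=X|v_p(t)|/|v_s(t)|$. The product is $X^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{apriori}]
Write $f\cdot g=\sum_xf_xg_x$, without conjugation. Suppose that $a\tilde a$ takes the same value $c_*$ at $\pm\infty$. Use \eqref{commutator} in \eqref{master} and sum by parts. For $\chi(x)=x$ we get
\begin{equation}\label{dilation}
\sum_{s\in\Lambda^*}(a_s\tilde a_s-c_*)+2\rho\sum_xf_x\sum_x\tilde f_x=2f\cdot L\tilde f+2\sum_xx(\varphi_x\tilde f_x+\tilde\varphi_xf_x).
\end{equation}
For $\chi=\chi_z$ we have $\chi_z(x)-\chi_z(y)=(y-x)\chi_z(x)\chi_z(y)$, so for $z\notin[0,N+1]$,
\begin{equation}\label{pole}
\sum_{s\in\Lambda^*}\frac{a_s\tilde a_s-c_*}{(s-z)^2-\frac14}+2\rho F^a(z)F^{\tilde a}(z)=2(\chi_zf)\cdot L(\chi_z\tilde f)-2\chi_z\cdot(\varphi\tilde f+\tilde\varphi f).
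\end{equation}
For $z\in\Lambda^*$, identity \eqref{pole} holds with $c_*=0$ and $s$ ranging over all of $\Z^*$, whatever the values at $\pm\infty$. We shall also use
\[
\sum_x|f_x|^2\le\tfrac14\|a\|^2,\qquad\kappa/4<1,\qquad\chi_z\chi_w=\frac{\chi_z-\chi_w}{z-w}.
\]

\emph{Step 1: the solution $v$.} Taking $a=\tilde a=v$ in \eqref{dilation} gives $\|v\|^2-(N+1)\le\frac\kappa4\|v\|^2$. So $\|v\|^2\le CN$. Then \eqref{pole} gives $|m_z|^2\le C/N$ for $z\in\mathcal W_\eta$.

\emph{Step 2: the bound on $S$.} Take $a=\tilde a=u^w$ in \eqref{pole}, with $c_*=m_w^2$. Let $z$ range over the connected set $\mathcal D=\{z:\dist(z,[0,N+1])\ge\eta N/2\}$. Since $S(w,w)=0$, the source term equals $-4S(w,z)/(z-w)$. On $\mathcal D$ we have $|z-w|\le C\dist(z,[0,N+1])$. So $U(z)=(z-w)S(w,z)$ satisfies
\[
|U(z)|\,|\rho U(z)+2|\le C_1R_w^2\qquad\text{on }\mathcal D .
\]
If $C_1R_w^2<1/\rho$, then $|U|$ never equals $1/\rho$. As $U(w)=0$, it stays below $1/\rho$, and so $|U|\le C_1R_w^2$. Otherwise the inequality gives $|U|\le C(1+R_w)\le CR_w$. In both cases $|U|\le CR_w$.

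This bounds $N|S(w,z)|$ by $CR_w$ when $|z-w|\ge\eta N/2$. The maximum principle in $z$ extends the bound to the disc $|z-w|<\eta N/2$.

\emph{Step 3: the bound on $R_w$.} Take $a=u^w$ and $\tilde a=\bar a$ in \eqref{dilation}. Since $x\chi_{\bar w}(x)=1+\bar w\chi_{\bar w}(x)$,
\[
\Big(1-\frac\kappa4\Big)\|u\|^2\le(N+1)|m_w|^2+4\Big|\sum_xf_x\Big|-2\rho\Big|\sum_xf_x\Big|^2+4|w||S(w,\bar w)| .
\]
By Steps 1 and 2 the right side is at most $C(1+R_w)$. Hence $R_w^2\le C(1+R_w)$, and $R_w\le C$.

\emph{Step 4: the bound on $\mathcal E_w$.} Fix $p\in\Lambda^*$ and let $a=v_pu-u_pv$. This solution has source $v_p\chi_w$, vanishes at $p$, and satisfies $|a_s|=Y_{p,s}$. Put
\[
\mathcal E(p)=\sum_{s\in\Z^*\setminus\{p\}}\frac{|a_s|^2}{(s-p)^2-\frac14}.
\]
For $x\in\Lambda$, the number $b_x/(x-p)$ is a convex combination of the two numbers $a_s/(s-p)$ with $s=x\pm\frac12$. The weights are $\frac{s-p}{2(x-p)}$, and the weight of $s=p$ is zero. The two weights attached to a given $s\neq p$ add up to $(s-p)^2/\big((s-p)^2-\frac14\big)$. By convexity, $\sum_x|\chi_p(x)b_x|^2\le\mathcal E(p)$, and so $\sum_x|\chi_p(x)f_x|^2\le\mathcal E(p)/4$.

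Now apply \eqref{pole} with $z=p$ and $\tilde a=\bar a$. Since $|p-\bar w|\ge\eta N$,
\[
\Big(1-\frac\kappa4\Big)\mathcal E(p)+2\rho|F^a(p)|^2\le\frac{4|v_p|}{\eta N}\big(|F^a(p)|+|F^a(\bar w)|\big).
\]
The first term on the right is at most $2\rho|F^a(p)|^2+Cv_p^2/N^2$. For the second, Steps 1--3 give
\[
|F^a(\bar w)|=|v_pS(w,\bar w)-u_pm_{\bar w}|\le C|v_p|/N+C|u_p|/\sqrt N .
\]
Therefore $\mathcal E(p)\le Cv_p^2N^{-2}+C|v_p||u_p|N^{-3/2}$. Summing over $p\in\Lambda^*$,
\[
\mathcal E_w\le C\|v\|^2N^{-2}+C\|v\|\|u\|N^{-3/2}\le C/N. \qedhere
\]
\end{proof}

\end{document}
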